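\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\newcommand\g{{\mathfrak g}}
\newcommand\h{{\mathfrak h}}
\newcommand\m{{\mathfrak m}}
\newcommand\n{{\mathfrak n}}
\newcommand\p{{\mathfrak p}}
\newcommand\q{{\mathfrak q}}
\newcommand\s{{\mathfrak s}}
\newcommand\z{{\mathfrak z}}
\newcommand\fa{{\mathfrak a}}
\newcommand\fk{{\mathfrak k}}
\newcommand\fl{{\mathfrak l}}
\newcommand\ft{{\mathfrak t}}
\newcommand\fu{{\mathfrak u}}
\newcommand\gl{\mathfrak{gl}}
\newcommand\fsl{\mathfrak{sl}}
\newcommand\K{\mathbb K}
\newcommand\Z{\mathbb Z}
\newcommand\D{\mathcal D}
\newcommand\cP{\mathcal P}
\newcommand\U{\mathcal U}
\newcommand\ZP{\operatorname{Z}}
\newcommand\ZA{\mathcal Z}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\SL{\operatorname{SL}}
\newcommand\tr{\operatorname{tr}}
\newcommand\id{\operatorname{id}}
\newcommand\quo{/\!/}
\newtheorem{Thm}{Theorem}[section]
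\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\numberwithin{equation}{section}
\title{Central invariants of homogeneous spaces of simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $G_0/H_0$ be a homogeneous space of an arbitrary linear algebraic group over an algebraically closed field of characteristic $0$, with $G_0,H_0$ connected. We show that its algebra of invariant differential operators, with finitely many central variables adjoined, is the algebra of invariant differential operators on a homogeneous space of any simple group of large rank. The same holds for all twists and for the Poisson algebras of symbols. We deduce that Knop's Harish-Chandra homomorphism need not be onto the center, which answers questions of Losev, and that the Duflo conjecture fails for simple groups, whichever shift is used.
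\end{abstract}
\maketitle

\section{Introduction}
The subject of this paper is the algebra of invariant differential operators on a homogeneous space $G/H$ with $G$ reductive and $H$ arbitrary. Its center is well understood when $G/H$ is affine or spherical. We show that without such an assumption the reductivity of $G$ imposes essentially no restriction on this algebra. The base field $\K$ is algebraically closed of characteristic $0$. An algebraic Lie algebra is the Lie algebra of a connected linear algebraic group.

Let $\h$ be a subalgebra of a finite-dimensional Lie algebra $\g$, and $\lambda$ a character of $\h$. Put $\h^\lambda:=\{\xi-\langle\lambda,\xi\rangle\mid \xi\in\h\}$ and
$$\cP_\lambda(\g,\h):=(S(\g)/S(\g)\h^\lambda)^\h,\qquad \D_\lambda(\g,\h):=(U(\g)/U(\g)\h^\lambda)^\h.$$
The first is a Poisson algebra and the second an associative one. We write $\ZP$ for Poisson centers and $\ZA$ for associative centers. The Duflo conjecture, \cite{Duflo}, predicts that there is a character $\delta$ of $\h$ with
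\begin{equation}\label{eq:Duflo}
\ZP(\cP_\lambda(\g,\h))\cong \ZA(\D_{\lambda+\delta}(\g,\h))\quad\text{for all }\lambda.
\end{equation}
The expected value of $\delta$ is the half-density character $\rho:=\frac12\tr_{\g/\h}\operatorname{ad}$.

Our main theorem is as follows.

\begin{Thm}\label{Thm:main}
Let $\g_0$ be an algebraic Lie algebra. There is an integer $r$ such that every simple Lie algebra $\g$ of sufficiently large rank contains an algebraic subalgebra $\g_0\ltimes\s$, with $\s$ solvable, having the following property. For any subalgebra $\h_0\subset\g_0$ and any character $\lambda$ of $\h:=\h_0\ltimes\s$ there are isomorphisms of Poisson, resp., associative algebras
$$\cP_\lambda(\g,\h)\cong\cP_{\lambda|_{\h_0}}(\g_0,\h_0)[t_1,\ldots,t_r],\qquad
\D_\lambda(\g,\h)\cong\D_{\lambda|_{\h_0}}(\g_0,\h_0)[t_1,\ldots,t_r],$$
where the variables $t_i$ are central.
\end{Thm}

Thus every enveloping algebra $U(\g_0)$, and every ring of invariants of a connected linear group, occurs for $\SL_N$ up to polynomial variables. The theorem also reduces the Duflo conjecture for algebraic Lie algebras to the case $\g=\fsl_N$. We settle that case in the negative.

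\begin{Thm}\label{Thm:Duflo}
Every simple Lie algebra $\g$ of sufficiently large rank has an algebraic subalgebra $\h$ such that \eqref{eq:Duflo} fails for every $\delta$, even as a statement about abstract $\K$-algebras. For $\delta=\rho$ it fails at $\lambda=0$.
\end{Thm}

We now compare these theorems with earlier work.

For a connected reductive group $G$ and a smooth $G$-variety $X_0$, Knop, \cite{Knop}, embedded the algebra $\K[T^*X_0]\cap\ZP(\K(T^*X_0)^G)$ into $\ZA(\D(X_0)^G)$. For affine and for spherical $X_0$ this Harish-Chandra homomorphism is onto. In particular, the Duflo conjecture holds for pairs of reductive groups. Losev, \cite{Losev}, compared the classical and quantum centers for all Hamiltonian actions of $G$ on affine symplectic varieties. He pointed out two questions that remain for non-affine $X_0$: does Knop's algebra exhaust $\ZP(\K[T^*X_0]^G)$, and does its image exhaust $\ZA(\D(X_0)^G)$? Both answers are negative already for homogeneous spaces.

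\begin{Cor}\label{Cor:Knop}
There are homogeneous spaces $X_0=G/H$, with $G$ simple and $H$ connected solvable, for which the transcendence degrees of $\ZP(\K[T^*X_0]^G)$ and $\ZA(\D(X_0)^G)$ exceed that of Knop's algebra by any prescribed number. There are also such spaces for which neither center is finitely generated.
\end{Cor}

Other partial results on the Duflo conjecture concern some Riemannian spaces, \cite{Rybnikov}, symmetric pairs, \cite{CT}, and nilpotent groups, \cite{Tanimura}. The general case is listed as open in \cite{Torossian,Grivaux}. Torossian, \cite{Torossian}, suggests that one might require $\lambda$ to be generic. Theorem \ref{Thm:Duflo} does not decide this weaker version, although Theorem \ref{Thm:main} reduces it, too, to simple groups.

Several known ideas enter the proofs. The unipotent group of Lemma \ref{Lem:B} is of the kind used by Nagata, \cite{Nagata}, and Mukai, \cite{Mukai}. We use the theorem of Gordeev and Popov, \cite{GP}, to present $\g_0$ as a stabilizer. The commutativity argument in Section \ref{SECTION_quadrics} is Hitchin's, \cite{Hitchin1}; see \cite{BEHLV,BL} for its recent use on intersections of two quadrics. The example of that section was suggested by the Beilinson--Drinfeld quantization of the Hitchin system, \cite{BD}, in which quadratic differentials are replaced by projective connections. We do not use their theorem.

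The paper is arranged as follows. Section \ref{SECTION_prelim} recalls standard properties of $\cP_\lambda$ and $\D_\lambda$. Section \ref{SECTION_inv} contains three lemmas from invariant theory, and Theorem \ref{Thm:main} is derived from them in Section \ref{SECTION_main}. In Section \ref{SECTION_quadrics} we construct a non-reductive Lie algebra and a subalgebra with a central symbol that does not lift. Corollary \ref{Cor:Knop} and Theorem \ref{Thm:Duflo} are proved in Section \ref{SECTION_appl}.

\section{Invariant differential operators}\label{SECTION_prelim}
Put $\U_\lambda(\g,\h):=U(\g)/U(\g)\h^\lambda$, and let $1_\lambda$ be the image of $1$ in this module. The algebra $S(\g)/S(\g)\h^\lambda$ consists of the regular functions on the affine space $\lambda+\h^\perp\subset\g^*$. Both spaces are filtered by degree, the adjoint action of $\h$ preserves the filtrations, and in both cases the associated graded $\h$-module is $S(\g/\h)=\K[\h^\perp]$. The top degree part of an element is called its \emph{symbol}. Taking symbols embeds $\operatorname{gr}\cP_\lambda$ and $\operatorname{gr}\D_\lambda$ into $\cP_0$ as subalgebras. In particular, $\cP_\lambda$ and $\D_\lambda$ are domains. An element $u\in\U_\lambda$ lies in $\D_\lambda$ if and only if $\xi u=\langle\lambda,\xi\rangle u$ for all $\xi\in\h$.

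\begin{Prop}\label{Prop:standard}
\begin{enumerate}
\item Adding to $\lambda$ the restriction of a character of $\g$ does not change $\cP_\lambda,\D_\lambda$ up to isomorphism.
\item If $\g$ and $\h$ are algebraic, then $\D_{2\rho-\lambda}\cong\D_\lambda^{op}$.
\end{enumerate}
\end{Prop}
\begin{proof}
For (1) use the automorphisms $\xi\mapsto\xi-\langle\nu,\xi\rangle$ of $S(\g)$ and $U(\g)$ given by a character $\nu$ of $\g$. For (2) recall that $\D_\lambda$ is the algebra of $G$-invariant $\lambda$-twisted differential operators on $G/H$, see \cite{Koornwinder} and \cite[Section 2]{BB}. The canonical bundle corresponds to $2\rho$, so the claim follows by passing to formal adjoints.
\end{proof}

\section{Three lemmas from invariant theory}\label{SECTION_inv}
Let $E$ be a finite-dimensional vector space. Put
$$V:=E\oplus\K e_1\oplus\K e_2,\qquad W:=V\oplus\K e_3,\qquad n:=\dim W.$$
We write $A\in\fsl(W)$ as $\left(\begin{smallmatrix}a&b\\ c&d\end{smallmatrix}\right)$ with $a\in\gl(V)$, $b\in V$, $c\in V^*$, $d\in\K$. Let $\chi=(\chi_2,\ldots,\chi_n)$ be the nonconstant coefficients of the characteristic polynomial of $A$. The vector group $V$ acts on $\fsl(W)$, an element $u$ acting as the conjugation by $1+u\otimes e_3^*$. We grade $\K[\fsl(W)]$ by \emph{weight}: the entries of $c$ have weight $1$, those of $b$ have weight $-1$, and the remaining ones have weight $0$.

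For a linear map $\alpha:E\to V$ set $X_\alpha:=\{A\in\fsl(W)\mid A|_E=\alpha\}$. This affine space is $V$-stable, and $\K[X_\alpha]$ inherits the grading. The functions $s:=c(e_1)$ and $t:=c(e_2)$ are $V$-invariant. We call $\alpha$ \emph{free} if it has no eigenvectors, that is, $\alpha v\notin\K v$ for all nonzero $v\in E$.

\begin{Lem}\label{Lem:A}
Let $\alpha$ be free and $R:=\K[X_\alpha]^V$.
\begin{enumerate}
\item The morphism $\chi:X_\alpha\to\K^{n-1}$ has a section along which $s=0$ and $t=1$.
\item $R$ has no nonzero elements of negative weight, and its weight $0$ part is $\K[\chi]$.
\item $R$ is a free $\K[s,t]$-module with a homogeneous basis.
\end{enumerate}
\end{Lem}
\begin{proof}
(1) For dimension reasons, some $w\in V$ is not of the form $\theta e_1-(\alpha-\theta)v$ with $\theta\in\K$, $v\in E$. Extend $\alpha$ to $a\in\gl(V)$ with $ae_1=w$, and put $c:=e_2^*$, $d:=-\tr a$. Then $\ker c$ contains no eigenvector of $a$, and hence no nonzero $a$-stable subspace. So $b\mapsto c\operatorname{adj}(x-a)b$ is an injective, and therefore bijective, map from $V$ to the polynomials in $x$ of degree at most $n-2$. It remains to use the identity
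$$\det(x-A)=(x-d)\det(x-a)-c\operatorname{adj}(x-a)b.$$

(2) Let $\Theta=\operatorname{diag}(\theta_1,\ldots,\theta_n)$ be traceless with distinct entries. Put $V_j:=(\alpha-\theta_j)E$ and $K:=\prod_j V_j^\perp$, where $V_j^\perp\subset V^*$. A point $\Psi=(\psi_j)\in K$ is the same as a linear map $V\to\K^n$ with $\Psi\alpha=\Theta\Psi|_E$. Let $K^\circ$ be the set of injective maps in $K$. We claim that $K\setminus K^\circ$ has codimension at least $2$.

For $J\subset\{1,\ldots,n\}$ put $V_J:=\bigcap_{i\in J}V_i$, with $V_\varnothing=V$. Assume that $0\neq V_J\subset V_j$ for some $j\notin J$. Every $v\in V_J$ is then $(\alpha-\theta_j)w$ for a unique $w\in E$. For $i\in J$ we have $(\theta_i-\theta_j)w=v-(\alpha-\theta_i)w\in V_i$. So $v\mapsto w$ is an automorphism of $V_J$. Any of its eigenvectors is an eigenvector of $\alpha$, which is impossible. By induction, either $V_J=0$ or $\dim V_J\leqslant n-1-|J|$. Now let $v\neq0$ and $J=\{j\mid v\in V_j\}$. The equation $\Psi v=0$ imposes $n-|J|$ independent conditions on $\Psi$, while the line $\K v$ varies in a family of dimension at most $n-2-|J|$. This proves the claim.

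Fix a volume form on $W$. Any $\Psi\in K^\circ$ extends to an isomorphism $g:W\to\K^n$ of determinant $1$, uniquely up to the action of $V$. The operator $g^{-1}\Theta g$ lies in $X_\alpha$, and every element of $X_\alpha$ with eigenvalues $\theta_j$ arises in this way. So an element $f\in R$ of weight $e$ defines a regular function $\tilde f(\Psi):=f(g^{-1}\Theta g)$ on $K^\circ$. By the claim, $\tilde f$ is a polynomial on $K$. Multiplying one $\psi_j$ by $\zeta\in\K^\times$ conjugates $g^{-1}\Theta g$ by $\operatorname{diag}(\id_V,\zeta)$. Hence $\tilde f$ is homogeneous of degree $e$ in each $\psi_j$. It vanishes if $e<0$ and is constant if $e=0$. By (1), operators with distinct eigenvalues are dense in $X_\alpha$. So $f=0$ for $e<0$. For $e=0$, the function $f$ is the pull-back under $\chi$ of its restriction to the section from (1).

(3) If $f\in R$ is divisible by $s$ in $\K[X_\alpha]$, then $f/s\in R$. So $s,t$ is a regular sequence in $R$. Since the weights of $R$ are bounded below, the graded Nakayama lemma shows that $R$ is free.
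\end{proof}

Fix distinct nonzero $\tau_1,\ldots,\tau_5\in\K$ and put $c_i:=t-\tau_is$. Consider the algebra
$$B:=\K[s,t,h_1,\ldots,h_5,b_1,\ldots,b_5]/(h_1+\ldots+h_5),$$
where $s,t$ have weight $1$, $h_i$ has weight $0$ and $b_i$ has weight $-1$. Let $R'\subset B$ be the common kernel of the derivations
\begin{equation}\label{eq:der}
\sum_i u_i\Bigl(c_i\frac{\partial}{\partial h_i}-2h_i\frac{\partial}{\partial b_i}\Bigr)
\end{equation}
for all $(u_i)\in\K^5$ with $\sum u_ic_i=0$. It contains the elements $\kappa_i:=h_i^2+b_ic_i$.

\begin{Lem}\label{Lem:B}
$R'$ has no nonzero elements of negative weight, and its weight $0$ part is $\K[\kappa_1,\ldots,\kappa_5]$.
\end{Lem}
\begin{proof}
Invert all $c_i$ and use $\kappa_i$ as coordinates in place of $b_i$. Consider the following linear form on the hyperplane $\sum h_i=0$:
$$\eta:=\frac1s\sum_i\frac{h_i}{c_i}=\frac1t\sum_i\frac{\tau_ih_i}{c_i}.$$
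It has weight $-2$. It is defined and nonzero at every point $(s,t)$ with $\prod c_i\neq0$, and it has a simple pole along each line $c_i=0$. The derivations \eqref{eq:der} fix $s,t,\kappa$ and translate $h$ by the vectors $(u_ic_i)$, which fill the three-dimensional space $\ker\eta$. So a nonzero $f\in R'$ of weight $e$ has the form
$$f=\sum_{j=0}^kf_j\eta^j,\qquad f_j\in\K[s,t,c_1^{-1},\ldots,c_5^{-1}][\kappa],\quad f_k\neq0,$$
where $f_j$ is homogeneous of degree $e+2j$ in $s,t$.

Fix $i$. Since $f\in B$, we can write $f=\sum_{j=0}^qg_j\bigl((\kappa_i-h_i^2)/c_i\bigr)^j$, where the $g_j$ are polynomials in $h,\kappa$ over the local ring $\K[s,t]_{(c_i)}$. Take $q$ minimal. If $q>0$, then $g_q$ is not divisible by $c_i$. So $c_i^qf$ is congruent modulo $c_i$ to a nonzero multiple of $(\kappa_i-h_i^2)^q$, whence $2q\leqslant k$. Thus $f$, and with it its component $f_k\eta^k$, has a pole of order at most $k/2$ along $c_i=0$. Therefore $f_k$ vanishes there to order at least $k/2$.

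This holds for all five $i$. So $f_k$ is a polynomial and $e+2k\geqslant 5k/2$. If $e\leqslant0$, we get $e=k=0$ and $f\in\K[\kappa]$.
\end{proof}

For a subspace $C\subset\Hom(E_1,E_2)$ put
$$\fl_C:=\{(x,y)\in\gl(E_1)\oplus\gl(E_2)\mid y\gamma-\gamma x\in C\text{ for all }\gamma\in C\}.$$

\begin{Lem}\label{Lem:C}
Let $\g_0$ be an algebraic Lie algebra. There are nonzero spaces $E_1,E_2$ and a subspace $C\subset\Hom(E_1,E_2)$ containing an injective map such that
\begin{enumerate}
\item $\fl_C=\g_0\oplus\ft_0$ as an algebraic Lie algebra, where $\ft_0$ is the Lie algebra of a torus and contains $\id_{E_1}$ and $\id_{E_2}$;
\item no element of $\fl_C$ has rank $1$ on $E_1\oplus E_2$.
\end{enumerate}
\end{Lem}
\begin{proof}
By \cite[Theorem 1]{GP}, every linear algebraic group over $\K$ is the automorphism group of a nonzero finite-dimensional nonassociative algebra. So $\g_0=\operatorname{Der}F_+$ for such an algebra $F_+$. Adjoin a unit: $F:=\K1\oplus F_+$. Define subspaces $C_i\subset\gl(F)$, $i\in\Z/6$, as follows. The space $C_1$ is spanned by the projector onto $\K1$ along $F_+$, the space $C_2$ consists of the left multiplications $L_v$, $v\in F_+$, and the other $C_i$ are zero.

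Suppose $[x,C_i]\subset C_i$ for all $i$. Taking traces, we see that $x$ commutes with the projector. After subtracting a scalar we have $x(1)=0$. Then $[x,L_v]=L_{x(v)}$, so $x$ is a derivation. Thus such $x$ form the algebra $\g_0\oplus\K\id$.

Put $E_1=E_2:=\bigoplus_{i\in\Z/6}F$. Let $C$ consist of the block matrices $(\gamma_{ji})$ in which $\gamma_{ii}$ and $\gamma_{i+1,i}$ are arbitrary scalars, $\gamma_{i+3,i}\in C_i$, and all other blocks vanish. It contains the identity. Let $(x,y)\in\fl_C$ and $i'\neq i$. One of the indices $j=i,i+1$ lies outside $\{i',i'+1,i'+3\}$. Let $\gamma\in C$ have $\gamma_{ji}=\id$ as its only nonzero block. The $(j,i')$-block of $y\gamma-\gamma x$ is $-x_{ii'}$, so $x_{ii'}=0$. Hence $x$ is block diagonal, and similarly so is $y$. The same elements $\gamma$ show that all twelve diagonal blocks agree modulo scalars. The remaining condition says that these blocks normalize every $C_i$. This gives (1), with $\ft_0$ consisting of the operators that are scalar on each block.

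An element of $\fl_C\setminus\ft_0$ has twelve nonzero blocks, and the rank of an element of $\ft_0$ is divisible by $\dim F\geqslant2$. This gives (2).
\end{proof}

\section{The proof of the main theorem}\label{SECTION_main}
Choose $E_1,E_2,C$ as in Lemma \ref{Lem:C}, and use the notation of Section \ref{SECTION_inv} with $E:=E_1\oplus E_2$. Put
$$\m:=\mathfrak{pgl}(W)\oplus\mathfrak{pgl}_2^{\oplus5},\qquad r:=n+4.$$
The trace form identifies $\m^*$ with the space of tuples $(A,A_1,\ldots,A_5)$, where $A\in\fsl(W)$ and $A_i=\left(\begin{smallmatrix}h_i&b_i\\ c_i&-h_i\end{smallmatrix}\right)$. Then $S(\m)^\m=\K[\chi,\kappa]$ is a polynomial algebra in $r$ variables.

The upper right corners form an abelian subalgebra $V\oplus\K^5\subset\m$. Let $z\in\m$ have the components $\operatorname{diag}(\id_V,0)$ and $\operatorname{diag}(1,0)$, so that $\operatorname{ad}z$ is the identity on $V\oplus\K^5$. Set
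$$\fu:=\Bigl\{(u,u_1,\ldots,u_5)\in V\oplus\K^5\Bigm| u+\sum_iu_i(e_2-\tau_ie_1)\in E\Bigr\},\qquad\s_1:=\K z\ltimes\fu.$$
The subspace $\s_1^\perp\subset\m^*$ is given by the equations
$$c|_E=0,\qquad c_i=t-\tau_is,\qquad h_1+\ldots+h_5=d.$$
The subalgebra $\q:=\Hom(V,E)\subset\gl(V)\subset\m$ commutes with $z$ and normalizes $\fu$. We have $\q^*=\Hom(E,V)$, and the projection $\s_1^\perp\to\q^*$ sends a tuple to $A|_E$. It is $\s_1$-invariant and $\q$-equivariant. Let $Y_\alpha$ be its fiber over $\alpha$.

\begin{Prop}\label{Prop:fiber}
If $\alpha$ is free, then $(\chi,\kappa):Y_\alpha\to\K^r$ is surjective and $\K[Y_\alpha]^{\s_1}=\K[\chi,\kappa]$.
\end{Prop}
\begin{proof}
Along the section of Lemma \ref{Lem:A}(1) all $c_i$ equal $1$, so the $\kappa_i$ can be given any values by varying the $b_i$. This proves surjectivity.

Filter $\K[Y_\alpha]$ by placing $\K[X_\alpha]$ in degree $0$, $h_i$ in degree $1$ and $b_i$ in degree $2$. The associated graded algebra is $\K[X_\alpha]\otimes_{\K[s,t]}B$. An element $(u,u_1,\ldots,u_5)\in\fu$ acts on $\K[X_\alpha]$ through $u$, and on $h_i,b_i$ by formula \eqref{eq:der}, which lowers the degree by one.

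Let $f$ be an $\s_1$-invariant and $\bar f$ its leading term. Invariance under $z$ says that $\bar f$ has weight $0$. Since $\fu\to V$ is surjective and $B$ is free over $\K[s,t]$, we have $\bar f\in R\otimes_{\K[s,t]}B$. The kernel of $\fu\to V$ induces exactly the derivations defining $R'$. As $R$ is free over $\K[s,t]$, we get $\bar f\in R\otimes_{\K[s,t]}R'$. By Lemmas \ref{Lem:A} and \ref{Lem:B}, $\bar f$ is a polynomial in $\chi,\kappa$. Subtract this polynomial from $f$ and use induction on the degree.
\end{proof}

Let $C^\perp\subset\Hom(E_2,E_1)$ be the annihilator of $C$. Define subalgebras of $\q$ by
$$\n_0:=C^\perp\oplus(E_1\otimes e_1^*),\qquad\fk:=\fl_C\ltimes\n_0.$$
Write $\alpha\in\q^*$ as $\alpha(v)=\alpha_0v+\phi_1(v)e_1+\phi_2(v)e_2$, where $\alpha_0\in\gl(E)$ and $\phi_i\in E^*$. Then $\alpha\in\fk^\perp$ if and only if $\phi_1|_{E_1}=0$ and $\alpha_0$ lies in the annihilator $\fa\subset\gl(E)$ of $\fl_C\oplus C^\perp$.

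\begin{Lem}\label{Lem:base}
\begin{enumerate}
\item The non-free maps have codimension at least $2$ in $\fk^\perp$.
\item $\K[\fk^\perp]^{\ft_0\ltimes\n_0}=\K$.
\end{enumerate}
\end{Lem}
\begin{proof}
(1) Let $0\neq v\in E$. A covector $\psi$ annihilates $\fa v$ if and only if $v\otimes\psi\in\fl_C\oplus C^\perp$. In this case $v\otimes\psi$ is block triangular, so its block diagonal part has rank at most $1$. That part vanishes by Lemma \ref{Lem:C}(2), and $v\otimes\psi\in C^\perp$. It follows that $\fa v=E$ for $v\notin E_1$, while $\fa v=E_1\oplus Cv\neq E_1$ for $v\in E_1$. So the requirements $\alpha_0v\in\K v$, $\phi_1(v)=\phi_2(v)=0$ impose $\dim E+1$ independent conditions on $\alpha$ in the first case, and at least $\dim E_1+1$ in the second. The line $\K v$ depends on $\dim E-1$, resp., $\dim E_1-1$ parameters. This proves (1).

(2) Write $\alpha_0=l+\beta+\gamma$, where $\beta\in\Hom(E_2,E_1)$, $\gamma\in C$, and $l$ lies in the annihilator $\fl_C^\perp$ of $\fl_C$ in $\gl(E_1)\oplus\gl(E_2)$. Let $f$ be an invariant. Since $\id_E\in\ft_0$, it does not depend on $\phi_1,\phi_2$. The element $u\otimes e_1^*$ translates $\alpha_0$ by $u\otimes\phi_1$, and these operators span $\Hom(E_2,E_1)$. So $f$ does not depend on $\beta$. Since $\id_{E_1}\in\ft_0$, it does not depend on $\gamma$ either. Finally, $f$ is killed by the derivatives along $[w,\gamma]$ for $w\in C^\perp$, $\gamma\in C$. By the definition of $\fl_C$, these vectors span $\fl_C^\perp$.
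\end{proof}

Now let $\g$ be simple of rank at least $n+10$. Its Dynkin diagram contains a chain of type $A_{n+9}$, and hence a subdiagram of type $A_{n-1}+5A_1$. So $\g=\n^-\oplus\z\oplus\m\oplus\n^+$, where $\z\oplus\m$ is a Levi subalgebra with center $\z$, and $\n^\pm$ are the nilradicals of two opposite parabolic subalgebras. Put
$$\ft:=\z\oplus\K z\oplus\ft_0,\qquad\n:=\n^+\oplus\fu\oplus\n_0,\qquad\s:=\ft\ltimes\n.$$
This is a solvable algebraic subalgebra of $\g$, and
\begin{equation}\label{eq:rel}
[\ft,\n]=\n,\qquad[\g_0,\ft]=0,\qquad[\g_0,\n]\subset\n.
\end{equation}

\begin{Prop}\label{Prop:graded}
For every subalgebra $\h_0\subset\g_0$ and $\h=\h_0\ltimes\s$, multiplication gives an isomorphism $S(\m)^\m\otimes S(\g_0/\h_0)\to S(\g/\h)^\s$.
\end{Prop}
\begin{proof}
First let $\h_0=\g_0$. The $\z$-invariants in $S(\g/\h)$ form the algebra $S(\m/(\fk+\s_1))$, on which $\n^+$ acts trivially. This is the algebra of functions on the vector space $Y:=\bigcup_{\alpha\in\fk^\perp}Y_\alpha$. Consider the morphism $(\alpha,\chi,\kappa):Y\to\fk^\perp\times\K^r$. By Proposition \ref{Prop:fiber} and Lemma \ref{Lem:base}(1), its image contains the complement of a closed subset of codimension at least $2$, and any $f\in\K[Y]^{\s_1}$ is constant on its general fibers. So $f$ is the pull-back of a quotient $p/q$ of coprime polynomials. Then $p$ vanishes at all zeros of $q$ that lie in the image, which forces $q$ to be constant. Thus $\K[Y]^{\s_1}=S(\m)^\m\otimes\K[\fk^\perp]$, and Lemma \ref{Lem:base}(2) completes this case.

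In general, $\s$ acts trivially on the subspace $\g_0/\h_0\subset\g/\h$. Filter $S(\g/\h)$ by the powers of the ideal generated by this subspace. The filtration is finite in each degree, and its associated graded is $S(\g/(\g_0+\s))\otimes S(\g_0/\h_0)$. By the first case, the $\s$-invariants of the latter form the algebra $S(\m)^\m\otimes S(\g_0/\h_0)$. The multiplication map lifts all of them to invariants of $S(\g/\h)$, so it is bijective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:main}]
By \eqref{eq:rel}, $\lambda$ vanishes on $\n$. The multiplication homomorphism $\ZA(U(\m))\otimes U(\g_0)\to U(\g)$ induces an $\h_0$-equivariant filtered map
$$\iota:\ZA(U(\m))\otimes\U_{\lambda|_{\h_0}}(\g_0,\h_0)\to\U_\lambda(\g,\h).$$
Its image consists of $\s$-invariants. Indeed, $\ft$ commutes with $\ZA(U(\m))$ and with $\g_0$. The algebra $\fu\oplus\n_0\subset\m$ commutes with $\ZA(U(\m))$ and is normalized by $\g_0$. Finally, $[\n^+,U(\m)]\subset U(\m)\n^+$.

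By Proposition \ref{Prop:graded}, $\operatorname{gr}\iota$ is a bijection onto $S(\g/\h)^\s$, which contains the symbols of all elements of $\U_\lambda(\g,\h)^\s$. So $\iota$ is a bijection onto $\U_\lambda(\g,\h)^\s$. Taking $\h_0$-invariants gives a bijection
$$\ZA(U(\m))\otimes\D_{\lambda|_{\h_0}}(\g_0,\h_0)\to\D_\lambda(\g,\h).$$
It is multiplicative because it is induced by an algebra homomorphism. The algebra $\ZA(U(\m))$ is polynomial in $r$ variables, so we have the second isomorphism of the theorem. The first one is obtained in the same way from the Poisson homomorphism $S(\m)^\m\otimes S(\g_0)\to S(\g)$.
\end{proof}

\section{Pencils of quadrics}\label{SECTION_quadrics}
The notation of Sections \ref{SECTION_inv} and \ref{SECTION_main} is not used here. Let $V=\K^6$ have the basis $e_1,\ldots,e_6$. Let $P\subset\SL_6$ be the stabilizer of the flag $\K e_1\subset\Pi:=\langle e_1,e_2,e_3\rangle$, and $\n$ the nilradical of its Lie algebra $\p$. Let $M$ be the space of pairs $(Q,Q')$ of symmetric bilinear forms on $V$. Define an operator $\varepsilon$ on $M$ by $\varepsilon(Q,Q')=(0,Q)$. The subspace
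$$C:=\{(Q,Q')\in M\mid Q|_\Pi=0,\ Q'(e_1,e_1)=0\}$$
is stable under $P$ and $\varepsilon$. Regarding $M^*$ as an abelian Lie algebra, we set
$$\g_1:=(\fsl_6\oplus\K\varepsilon)\ltimes M^*,\qquad\h_1:=(\p\oplus\K\varepsilon)\ltimes C^\perp.$$
Note that $\dim\g_1/\h_1=46$. In this section $\cP_\lambda,\D_\lambda,\U_\lambda$ refer to this pair, and $R:=\cP_0$.

A character $\lambda$ of $\h_1$ vanishes on $C^\perp=[\p,C^\perp]$. In view of Proposition \ref{Prop:standard}(1), we consider only characters vanishing on $\varepsilon$. We write them as pairs $(\lambda_1,\lambda_3)$, where $\lambda_i:=\langle\lambda,E_{ii}-E_{i+1,i+1}\rangle$. The trace characters of $\fsl_6/\p$ and $M^*/C^\perp$ are $(-3,-5)$ and $(-2,-4)$, so $\rho=(-\frac52,-\frac92)$.

All our spaces are graded by the degree in $M^*$, which we call the \emph{$M$-degree}. The components of $R$ are denoted by $R_d$.

The trace form identifies $\h_1^\perp$ with the set of triples $(N,Q,Q')\in\n\times C$. The group $P$ and the operator $\varepsilon$ act on it in the natural way. The algebra $C^\perp=S^2\Pi\oplus\K e_1^2$ fixes $Q,Q'$ and translates $N$ along the operators
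\begin{equation}\label{eq:shifts}
v\otimes Q(v,\cdot)\quad(v\in\Pi),\qquad e_1\otimes Q'(e_1,\cdot).
\end{equation}
For $i=1,2,3$ consider the rows
$$N_i:=(N_{i4},N_{i5},N_{i6}),\quad B_i:=(Q_{i4},Q_{i5},Q_{i6}),\quad B_i':=(Q'_{i4},Q'_{i5},Q'_{i6}).$$
Thus $N$ has three \emph{blocks}: $(N_{12},N_{13})$, $N_1$ and $(N_2,N_3)$. The translations of the first kind in \eqref{eq:shifts} are $N_i\mapsto N_i+\sum_jS_{ij}B_j$ with $(S_{ij})$ symmetric. Those of the second kind add one and the same multiple of $Q'_{1j}$ to each $N_{1j}$. Put
\begin{gather*}
X:=\det(B_1,N_2,B_2)+\det(B_1,N_3,B_3),\qquad Y:=N_{12}Q'_{13}-N_{13}Q'_{12},\\
\sigma:=XY,\qquad y:=\det(B_1,B_2,B_3).
\end{gather*}
The functions $X,Y,y$ are invariant under $C^\perp$ and $\varepsilon$. They do not depend on the choice of a basis adapted to the flag if they are regarded as taking values in the lines $(\K e_1)^*\otimes\det(V/\Pi)^*$, $\det(\Pi/\K e_1)^*$ and $\det V^*$, respectively. So $X$ and $Y$ are $P$-semi-invariants of opposite weights, namely $(1,-1)$ and $(-1,1)$, and $\sigma,y\in R_3$.

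\begin{Lem}\label{Lem:findim}
All $R_d$ are finite-dimensional, and $R_0=\K$.
\end{Lem}
\begin{proof}
Let $f\in R_d$, and fix $i\leqslant3<j$. The operator $D:=\sum_{l>3}Q_{il}\,\partial/\partial N_{il}$ kills $f$. Put $D':=\partial/\partial Q_{ij}$. Then $[D',D]=\partial/\partial N_{ij}$ commutes with $D$ and $D'$, so
$$0=D^{d+1}D'^{\,d+1}f=(-1)^{d+1}(d+1)!\,(\partial/\partial N_{ij})^{d+1}f.$$
The operator $\sum_lQ'_{1l}\,\partial/\partial N_{1l}$ gives the same conclusion for $N_{12}$ and $N_{13}$. Hence $f$ has degree at most $d$ in each entry of $N$.
\end{proof}

\begin{Prop}\label{Prop:comm}
The algebra $R$ is Poisson commutative, and its elements are even in $N$.
\end{Prop}
\begin{proof}
Everything is defined over $\mathbb Q$, so we may assume that $\K=\mathbb C$. For a general $m=(Q,Q')\in M$ consider the variety $Z_m:=\{gP\in\SL_6/P\mid g^{-1}m\in C\}$. It consists of a point of the intersection $F\subset\mathbb P^5$ of the two quadrics, together with a plane on the quadric $Q$ through this point. It is the zero locus of a general section of a globally generated bundle, and so is cut out transversally.

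The map $T^*\SL_6\to(\fsl_6\ltimes M^*)^*$, $(g,N)\mapsto(N,g^{-1}m)$, is Poisson. The preimage of $\n\times C$ is a coisotropic subvariety with reduction $T^*Z_m$. To obtain the reduction one divides by $P$ and by the conormal directions of $Z_m$, and the latter are spanned by the operators \eqref{eq:shifts}. So we have Poisson homomorphisms $R\to\K[T^*Z_m]$. They are jointly injective for general $m$, because $\SL_6\times^PC\to M$ is dominant. It is therefore enough to show that, for each component $Z$ of $Z_m$, the regular functions on $T^*Z$ commute and are even along the cotangent fibers.

The families of planes on the quadrics of the pencil spanned by $Q,Q'$ are parametrized by a curve $\Gamma$ of genus $2$. The planes through a point $x\in F$ form a $\mathbb P^1$-bundle $\mathbb P(\mathcal E_x)$ over $\Gamma$. By \cite{Newstead,NR}, see also \cite[Section 4.1]{Hitchin2}, this construction identifies $F$ with the moduli space of stable rank $2$ bundles on $\Gamma$ with a fixed determinant $\Delta$ of degree $1$. The component $Z$ corresponds to one of the two families of planes on $Q$, that is, to a point $u\in\Gamma$. So $Z$ is the moduli space of pairs $(\mathcal E,\ell)$, where $\mathcal E\in F$ and $\ell$ is a line in the fiber of $\mathcal E$ at $u$.

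By Serre duality, a cotangent vector at $(\mathcal E,\ell)$ is a traceless map $\Phi:\mathcal E\to\mathcal E\otimes K_\Gamma(u)$ whose residue at $u$ kills $\ell$. We get the Hitchin map $\det:T^*Z\to H^0(\Gamma,K_\Gamma^2(u))\cong\K^4$. The bundle $K_\Gamma^2(u)$ has degree $5$ and hence no base points. So a general section $q$ of it has six simple zeros as a section of $K_\Gamma(u)^2$, one of them being $u$. The spectral double cover $\pi:\Sigma\to\Gamma$ is then smooth of genus $6$.

By \cite{BNR}, the pairs $(\mathcal E,\Phi)$ with $\det\mathcal E\cong\Delta$ and $\det\Phi=q$ correspond, via $\mathcal E=\pi_*L$, to the line bundles $L$ of degree $4$ on $\Sigma$ with a fixed norm. These form an abelian variety $\mathcal A$ of dimension $4$. Since $\Sigma$ is smooth, the residue of $\Phi$ is a nonzero nilpotent operator, so it determines $\ell$. If $\pi_*L$ is not stable, it receives a nonzero map from a line bundle $L'$ of degree $1$. Then $L\cong\pi^*L'(p_1+p_2)$ for some $p_1,p_2\in\Sigma$, and the norm condition leaves finitely many $L'$ for given $p_1,p_2$. So such $L$ form a subset of dimension at most $2$.

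Thus the general fiber of the Hitchin map is the complement of a subset of codimension at least $2$ in $\mathcal A$. All regular functions on it are constant. The Liouville form restricted to it extends to $\mathcal A$ and is therefore closed, so the fiber is Lagrangian. It follows that any two regular functions on $T^*Z$ commute. They are even because the fibers are stable under $\Phi\mapsto-\Phi$.
\end{proof}

\begin{Prop}\label{Prop:classical}
If $\lambda\neq0$, then $\sigma$ is not the symbol of an element of $\cP_\lambda$.
\end{Prop}
\begin{proof}
The space $\lambda+\h_1^\perp$ consists of the triples $(\Lambda+N,Q,Q')$, where $\Lambda$ is a fixed nonzero central element of the block diagonal Levi subalgebra of $\p$. Suppose $f\in\cP_\lambda$ has symbol $\sigma$. We may assume that $f$, like $\sigma$, has bidegree $(2,1)$ in $(Q,Q')$. Then $f=f_2+f_1+f_0$, where $f_j$ has degree $j$ in $N$ and $f_2=\sigma$. Each $f_j$ is invariant under the Levi subgroup, $C^\perp$ and $\varepsilon$. Invariance under $p\in\n$ reads
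\begin{equation}\label{eq:step}
D_pf_j+\partial_{[p,\Lambda]}f_{j+1}=0\qquad(j=0,1).
\end{equation}
Here $D_p$ is the velocity vector field of $p$ on $\n\times C$, and $\partial$ denotes a directional derivative in $N$.

We will use the following observation. Let $g\in\K[C]$ be invariant under the subgroup $\SL_2\times\SL_3$ of the Levi subgroup, and suppose no index is repeated in any monomial of $g$. Then no monomial of $g$ has a factor $Q_{ij}$ or $Q'_{ij}$ with $\{i,j\}=\{2,3\}$ or $i,j\geqslant4$. Indeed, the substitution $e_i\mapsto e_j$, $e_j\mapsto-e_i$ changes the sign of such a monomial.

\emph{Step 1: $f_0=0$.} By torus invariance, each monomial of $f_0$ contains each index once. By the observation, the indices $4,5,6$ are paired with $1,2,3$. Invariance under $\SL_2\times\SL_3$ now gives $f_0=ay_1+b(y_2+y_3)$, where $a,b\in\K$ and $y_i$ is obtained from $y$ by replacing $B_i$ with $B_i'$. Invariance under $\varepsilon$ gives $a+2b=0$.

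At a given point apply \eqref{eq:step} with $p=e_2\otimes Q(e_2,\cdot)$. Then $[p,\Lambda]$ is a multiple of $p$, which is one of the directions \eqref{eq:shifts}. So $D_pf_0=0$ at this point. On the other hand, $D_pB_i=0$ and $D_pB_i'=-Q'_{i2}B_2$ there, whence $D_pf_0=-bQ'_{22}y$. So $b=0$, and then $a=0$.

\emph{Step 2: $f_1=0$.} The space $[\n,\Lambda]$ contains at least two of the three blocks. By \eqref{eq:step} and Step 1, $f_1$ involves at most one block of $N$. We use its invariance under the translations \eqref{eq:shifts}.

If the block is $N_1$, then $f_1=0$, since $B_1,B_2,B_3$ are independent at a general point. If the block is $(N_{12},N_{13})$, then $f_1=gY$. If it is $(N_2,N_3)$, then the translations span a hyperplane in this six-dimensional space, so $f_1=gX$. In the last two cases $g\in\K[C]$, because the coefficients of $Y$, as well as those of $X$, have no common factor. The polynomial $g$ is $\SL_2\times\SL_3$-invariant. Its monomials have the indices $1,4,5,6$ in the former case and $2,3$ in the latter. By the observation, $g=0$.

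Now \eqref{eq:step} shows that $\sigma$ involves at most one block of $N$, which is false.
\end{proof}

\begin{Prop}\label{Prop:quantum}
$\sigma$ is not the symbol of an element of $\D_\rho$.
\end{Prop}
\begin{proof}
We first lift $\sigma$ at two other characters. Write $X=\sum X_{ij}N_{ij}$, where $i=2,3$ and $j=4,5,6$. Consider the following elements of $U(\g_1)$:
$$\widehat X:=\sum E_{ji}X_{ij},\qquad\widehat Y:=E_{21}Q'_{13}-E_{31}Q'_{12}.$$
The vectors $\widehat X1_\mu,\widehat Y1_\mu\in\U_\mu$ have symbols $X,Y$. They are eigenvectors for the Levi subalgebra, of weights $\mu+(1,-1)$ and $\mu+(-1,1)$. They are killed by $\varepsilon$ and $C^\perp$, since on elements of first order in $\fsl_6$ these act as they do on the symbols.

The algebra $\p$ is generated by its Levi subalgebra, $E_{12}$ and $E_{34}$. The matrix unit $E_{kl}$ acts on $Q_{ij},Q'_{ij}$ as the derivation replacing the index $l$ by $k$. One sees directly that $E_{34}\widehat Y1_\mu=E_{12}\widehat X1_\mu=0$. Further,
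\begin{align*}
E_{12}\widehat Y1_\mu&=\bigl((E_{11}-E_{22})Q'_{13}+E_{32}Q'_{12}\bigr)1_\mu=(\mu_1+2)Q'_{13}1_\mu,\\
E_{34}\widehat X1_\mu&=\bigl((E_{33}-E_{44})X_{34}+E_{32}X_{24}-E_{54}X_{35}-E_{64}X_{36}\bigr)1_\mu=(\mu_3+4)X_{34}1_\mu.
\end{align*}
So $\widehat Y$ takes $\h_1$-eigenvectors of weight $(-2,-5)$ to $\h_1$-eigenvectors of weight $(-3,-4)$, and $\widehat X$ takes the latter back to the former. Put $\lambda:=(\frac12,-\frac12)$. The two weights are $\rho\pm\lambda$. We conclude that $\widehat X\widehat Y1_{\rho+\lambda}\in\D_{\rho+\lambda}$ and $\widehat Y\widehat X1_{\rho-\lambda}\in\D_{\rho-\lambda}$. Both elements have symbol $\sigma$.

Assume that $\sigma$ lifts to $\D_\rho$ as well. We may take the lift of $M$-degree $3$. We are going to interpolate between the three lifts. Put $\h':=\ker\lambda\subset\h_1$ and $\U:=\U_{\rho|_{\h'}}(\g_1,\h')$. Choose $\xi_0\in\p$ with $\langle\lambda,\xi_0\rangle=1$. Right multiplication by $t:=\xi_0-\langle\rho,\xi_0\rangle$ is well defined on $\U$ and commutes with the adjoint action of $\h_1$. A PBW basis compatible with the $M$-degree identifies $\U$ with $S(\g_1/\h_1)[t]$ as a filtered $\K[t]$-module, and $\U/\U(t-j)=\U_{\rho+j\lambda}$.

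Let $f=u_0+u_1t+u_2t^2\in\U$ specialize to the three lifts at $t=-1,0,1$. All $u_i$ have $M$-degree $3$. The element $u_0$ has degree $5$ and symbol $\sigma$, while $u_1,u_2$ have degree at most $4$. For $\xi\in\h_1$ the element $[\xi,f]$ is divisible by $t^3-t$. Let $\bar f\in S(\g_1/\h')$ be the symbol of $f$. Then $\xi\cdot\bar f$ is divisible by $t^3$.

If $\deg u_2=4$, then $\bar f=\bar u_2t^2$, and $\bar u_2$ is invariant modulo $t$. So it is a nonzero element of $R$ that is linear in $N$, contrary to Proposition \ref{Prop:comm}. Hence $\deg\bar f=5$ and $\bar f\equiv\sigma$ modulo $t$. Every monomial of $\xi\cdot\bar f$ has degree $5$ and $M$-degree at least $3$, so it cannot be divisible by $t^3$. Therefore $\bar f$ is invariant. Setting $t=1$ gives an element of $\cP_\lambda$ with symbol $\sigma$, which contradicts Proposition \ref{Prop:classical}.
\end{proof}

\section{Some applications}\label{SECTION_appl}
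We begin with the Harish-Chandra homomorphism.

\begin{proof}[Proof of Corollary \ref{Cor:Knop}]
Let $\g,\h,\m,r$ be as in Section \ref{SECTION_main}, with $\h_0$ algebraic, and let $H\subset G$ be the corresponding connected groups. Then $\K[T^*X_0]^G=\cP_0(\g,\h)$ and $\D(X_0)^G=\D_0(\g,\h)$.

Let $f\in\ZP(\K(T^*X_0)^G)$. By the Rosenlicht theorem, the Hamiltonian vector field of $f$ is tangent to general $G$-orbits. So $f$ is locally constant on general fibers of the moment map. It is invariant, and each fiber of $\g^*\to\g^*\quo G$ has finitely many orbits. Hence $f$ is algebraic over the image of $S(\g)^\g$. Conversely, any invariant algebraic over this image is central. Since $\h\supset\z\oplus\n^+$, the image lies in $S(\m)^\m$, and $S(\m)^\m$ is finite over it. So Knop's algebra has transcendence degree $r$.

Take $\g_0$ abelian of dimension $d$ and $\h_0=0$. By Theorem \ref{Thm:main}, both centers are polynomial algebras in $r+d$ variables. Next, let $\g_0=\h_0\ltimes W$, where $W$ is an $\h_0$-module. Then both centers are isomorphic to $S(W)^{\h_0}[t_1,\ldots,t_r]$. By \cite{Nagata}, this algebra is not finitely generated for a suitable representation of a connected solvable group.
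\end{proof}

The results of Section \ref{SECTION_quadrics} distinguish the two centers as graded algebras. To deduce Theorem \ref{Thm:Duflo}, we make the grading visible to abstract isomorphisms. Let $S=\bigoplus_jS_j$ be the polynomial algebra $\K[x_1,\ldots,x_k]$, $k\geqslant2$. For a nonnegatively graded algebra $B$ consider the Segre product $B^\#:=\bigoplus_jB_j\otimes S_j$.

\begin{Lem}\label{Lem:rigid}
Let $B,Z$ be nonnegatively graded commutative domains with $B_0=Z_0=\K$. Suppose that $2\leqslant\dim B_1<\infty$, $\dim Z_1<\dim B_1$ and $\operatorname{trdeg}Z<k$. Then the $\K$-algebras $A:=B^\#[t_1,\ldots,t_r]$ and $A':=Z^\#[t_1,\ldots,t_r]$ are not isomorphic.
\end{Lem}
\begin{proof}
Grade $A,A'$ with $\deg t_i=0$. Let us check that every derivation of $A$ preserves the ideal $A_+$. It suffices to show that a homogeneous derivation $\partial$ of degree $-d<0$ kills $A_d$. Let $d=1$, let $b,b'\in B_1$ be linearly independent, and let $i\neq j$. Applying $\partial$ to $(bx_i)(b'x_j)=(bx_j)(b'x_i)$ gives $\partial(bx_i)b'=\partial(b'x_i)b$, so $\partial(bx_i)=0$. If $d>1$, then $\partial A_1=0$. Take $b\in B_d$, $0\neq b'\in B_1$ and distinct monomials $m,m'\in S_d$. Applying $\partial$ to $(bm)(b'^dm')=(bm')(b'^dm)$ gives $\partial(bm)=0$.

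Suppose $\Phi:A'\to A$ is an isomorphism. The prime ideal $J:=\Phi^{-1}(A_+)$ is stable under all derivations. Using the Euler derivation and the $\partial/\partial t_i$, we see that $J$ is graded and contained in $A'_+$. Both $A'/J$ and $A'/A'_+$ are polynomial algebras in $r$ variables, so $J=A'_+$. In particular, $Z\neq\K$.

Let $K$ be the fraction field of $B[t_1,\ldots,t_r]$, so that $A\subset K[x]:=K[x_1,\ldots,x_k]$. Extend $\Phi$ to the fraction fields, and write $\Phi(x_i/x_1)=\xi_i/\xi_1$, where $\xi_1,\ldots,\xi_k\in K[x]$ have no common factor. For $z\in Z_d$ the fraction $\varphi(z):=\Phi(zx_i^d)/\xi_i^d$ does not depend on $i$, and hence lies in $K[x]$. We get a homomorphism $\varphi:Z\to K[x]$ with $\Phi(zm)=\varphi(z)m(\xi)$ for $z\in Z_d$, $m\in S_d$.

The set $A_+=\Phi(A'_+)$ generates the ideal $I:=(x_1,\ldots,x_k)$ of $K[x]$. If $\varphi(Z_+)\subset I$, then $\varphi(Z_+)$ also generates $I$. It then contains $k$ elements with independent differentials, contrary to $\operatorname{trdeg}Z<k$. So $\varphi(z)\notin I$ for some $z\in Z_d$, $d>0$. As $\varphi(z)\xi_i^d\in I$, all $\xi_i$ lie in $I$. Therefore $\Phi(A'_{\geqslant2})\subset I^2\cap A=A_{\geqslant2}$, and $\Phi$ induces a surjection $A'_+/A'_{\geqslant2}\to A_+/A_{\geqslant2}$. These are free modules of ranks $k\dim Z_1$ and $k\dim B_1$ over $A'/A'_+\cong A/A_+$. This is a contradiction.
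\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Duflo}]
Take $k=47$ and put
$$\g_0:=\K\tau\ltimes(\g_1\oplus\K^k),\qquad\h_0:=\K\tau\ltimes\h_1.$$
Here $\K^k$ is abelian, and $\tau$ acts by $0$ on $\fsl_6\oplus\K\varepsilon$, by $1$ on $M^*$ and by $-3$ on $\K^k$. This is an algebraic pair. Let $\h\subset\g$ be the algebraic pair produced from it by Theorem \ref{Thm:main}.

For a character $\mu$ of $\h$ let $\bar\mu=(\mu_1,\mu_3)$ be its restriction to $\p$. The values of $\mu$ on $\tau$ and $\varepsilon$ come from a character of $\g_0$, so they can be ignored. The algebra $\g_0$ acts on $\g/(\g_0+\s)$, and its subalgebra $\fsl_6$ acts there with zero trace. So the half-density character $\rho$ of $(\g,\h)$ satisfies $\bar\rho=(-\frac52,-\frac92)$, which is the half-density character of $(\g_1,\h_1)$.

For an algebra $T$ graded by the $M$-degree, put $T^{(3)}:=\bigoplus_jT_{3j}$, with $T_{3j}$ in degree $j$. Taking $\tau$-invariants, we find
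$$\cP_{\mu|_{\h_0}}(\g_0,\h_0)\cong\bigl(\cP_{\bar\mu}(\g_1,\h_1)^{(3)}\bigr)^\#,\qquad\D_{\mu|_{\h_0}}(\g_0,\h_0)\cong\bigl(\D_{\bar\mu}(\g_1,\h_1)^{(3)}\bigr)^\#.$$
Passing to the center commutes with $\#$ and with adjoining central variables. So the center of $\cP_\mu(\g,\h)$, resp., $\D_\mu(\g,\h)$, is $Z^\#[t_1,\ldots,t_r]$, where $Z$ is the center of $\cP_{\bar\mu}(\g_1,\h_1)^{(3)}$, resp., $\D_{\bar\mu}(\g_1,\h_1)^{(3)}$.

Put $B:=R^{(3)}$. By Proposition \ref{Prop:comm}, $\ZP(\cP_0(\g,\h))\cong B^\#[t_1,\ldots,t_r]$. By Lemma \ref{Lem:findim}, $B_0=\K$ and $B_1$ is finite-dimensional. It contains $\sigma$ and $y$, so $\dim B_1\geqslant2$. For each $Z$ as above, $\operatorname{gr}Z$ embeds into $B$. Hence $Z$ is a domain, $Z_0=\K$ and $\operatorname{trdeg}Z\leqslant\dim\g_1/\h_1<k$. Moreover, $\dim Z_1<\dim B_1$ whenever $\sigma$ is not the symbol of an element of $Z$. Lemma \ref{Lem:rigid} and Propositions \ref{Prop:classical} and \ref{Prop:quantum} now give
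\begin{align}
\ZP(\cP_0(\g,\h))&\not\cong\ZP(\cP_\mu(\g,\h))&&\text{if }\bar\mu\neq0,\label{eq:A}\\
\ZP(\cP_0(\g,\h))&\not\cong\ZA(\D_\mu(\g,\h))&&\text{if }\bar\mu=\bar\rho.\label{eq:B}
\end{align}

Let $\delta$ be any character of $\h$. If $\bar\delta=\bar\rho$, then \eqref{eq:Duflo} fails at $\lambda=0$ by \eqref{eq:B}. Otherwise put $\mu:=2(\rho-\delta)$, so that $\bar\mu\neq0$. By Proposition \ref{Prop:standard}(2), the algebras $\D_\delta(\g,\h)$ and $\D_{\mu+\delta}(\g,\h)$ have isomorphic centers. By \eqref{eq:A}, the algebras $\cP_0(\g,\h)$ and $\cP_\mu(\g,\h)$ do not. So \eqref{eq:Duflo} fails at $\lambda=0$ or at $\lambda=\mu$.
\end{proof}

\end{document}
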